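\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rl}{{\rm l}}
\newcommand{\rr}{{\rm r}}
\newcommand{\rb}{{\rm b}}
\newcommand{\cW}{{\cal W}}
\newcommand{\E}{{\bf E}}
\newcommand{\hyp}{{}_2F_1}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\title{Conformal invariance of the two-boundary loop model\\ at the percolation point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jacobsen and Saleur predicted that a critical loop model stays conformally invariant when the loops touching a boundary receive an arbitrary weight. We prove this for crossing probabilities and ratios of partition functions in the honeycomb loop model with bulk weight $n=1$, that is, in critical site percolation. There are two distinguished polygonal boundaries, carrying explicit local fugacities. Their loop weights $n_\rl,n_\rr>0$ are arbitrary, and the weight $n_\rb$ of loops touching both ranges over an interval containing $(0,\min(n_\rl,n_\rr)]$. The Cardy--Smirnov formula survives in Carleson's form, with the equilateral triangle replaced by a circular triangle whose angles encode the three weights. The partition function satisfies in the limit the null-vector equation with the conformal weights conjectured by Dubail, Jacobsen and Saleur.
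\end{abstract}

\section{Introduction}

A two-dimensional critical model is expected to admit a definite list of conformally invariant boundary conditions. For loop models this list should be a continuum: the weight of the loops that touch the boundary can be changed at will without destroying conformal invariance.

This prediction was made in \cite{JS1}. The model with two distinguished boundaries was analysed combinatorially in \cite{JS2}, as a preparation for its conformal field theory, and its conformal weights were conjectured in \cite{DJS}. The purpose of this paper is to derive them from the lattice when the bulk loop weight is one. The usual tools of percolation do not apply directly. The reweighting is non-local, it involves a diverging number of loops, and it is in general not monotone.

Let $\Omega$ be a Jordan domain with three boundary points $a,d,b$ in counterclockwise order. They cut the boundary into the open arcs $I_\rl=(a,d)$, $I_\rr=(d,b)$ and $J=(b,a)$. We assume that $I_\rl$ and $I_\rr$ are polygonal, with sides parallel to the three directions of the triangular lattice. The arc $J$ is arbitrary. Let $\Omega_\delta$ be a union of triangles of the lattice of mesh $\delta$, bounded by a simple cycle with three marked sites. We require its three arcs to converge uniformly, as curves, to those of $\Omega$, the first two being polygonal with the same sides up to small displacements. We use the same names for the discrete arcs and points, and write $I$ for the arc from $a$ to $b$ through $d$.

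Fix a bond $z$ of $J$. Colour the sites of $J$ white from $b$ to $z$ and black from $z$ to $a$, endpoints included, and colour $d$ white. The other sites are coloured freely. If we surround $I$ by white sites, the loops touching it are the outer contours of the black clusters that meet it. A colouring is weighted by the following table, in which $k\in\{\rl,\rr\}$ and the cluster containing the black part of $J$ is not counted:
\begin{equation}\label{model}
\begin{tabular}{l|l}
Object & Weight\\ \hline
Black cluster meeting neither $I_\rl$ nor $I_\rr$ & $1$\\
Black cluster meeting $I_\rl$ only & $n_\rl$\\
Black cluster meeting $I_\rr$ only & $n_\rr$\\
Black cluster meeting both & $n_\rb$\\
Black site of $I_k$ & $\mu_k$\\
Maximal run of black sites along $I_k$ & $\nu_k$
\end{tabular}
\end{equation}
Following \cite{JS2,DJS} we write
\begin{equation}\label{param}
n_k=\frac{\sin\frac{\pi(r_k+1)}3}{\sin\frac{\pi r_k}3},\qquad
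n_\rb=\frac{\sin\pi A\,\sin\pi B}{\sin\frac{\pi r_\rl}3\sin\frac{\pi r_\rr}3},\qquad
A,B=\frac{r_\rl+r_\rr+1\mp r_\rb}6 .
\end{equation}
As $r_k$ runs through $(0,2)$, the weight $n_k$ takes every positive value once. The two local fugacities are fixed to the positive values
\begin{equation}\label{fug}
\mu_k=\frac{\sin\frac{\pi r_k}6}{\cos\frac{\pi(r_k+1)}6},\qquad
\nu_k=\frac{\sqrt3\,\cos\frac{\pi r_k}6}{\cos\frac{\pi(r_k+1)}6}.
\end{equation}
Let $Z(z)=Z_\rl(z)+Z_\rr(z)$ be the partition function, where $Z_\rr$ collects the colourings in which a black path joins the black part of $J$ to $I_\rr$.

\begin{theorem}\label{main}
Let $n_\rl,n_\rr>0$, and assume that
\begin{equation}\label{range}
0<r_\rb<3-|r_\rl+r_\rr-2|,\qquad n_\rb\le 1+n_\rl n_\rr .
\end{equation}
Let $z_\delta,z'_\delta$ be bonds of $J$ converging to points $z,z'\in J$. Let $x,x'\in(0,1)$ be the images of $z,z'$ under the conformal map from $\Omega$ to the upper half-plane that sends $(b,a,d)$ to $(0,1,\infty)$. Put $\rho=r_\rr/3$. Then
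\[
\lim_{\delta\to0}\frac{Z_\rl(z_\delta)}{Z(z_\delta)}=\Psi(x),\qquad
\lim_{\delta\to0}\frac{Z(z_\delta)}{Z(z'_\delta)}=\frac{Y(x)}{Y(x')},
\]
where
\begin{align}
\Psi(x)&=\frac{\Gamma(1-\rho)\Gamma(1+\rho-A)\Gamma(1+\rho-B)}{\Gamma(1+\rho)\Gamma(1-A)\Gamma(1-B)}\;
\frac{x^\rho\,\hyp(A,B;1+\rho;x)}{\hyp(A-\rho,B-\rho;1-\rho;x)},\label{Psi}\\
Y(x)&=x^{(1-r_\rr)/6}(1-x)^{(r_\rl-1)/6}\,\hyp(A-\rho,B-\rho;1-\rho;x).\label{Y}
\end{align}
\end{theorem}

In the first range of (\ref{range}), $n_\rb$ decreases to $0$ as $r_\rb$ increases, and it equals $\min(n_\rl,n_\rr)$ at $r_\rb=1+|r_\rl-r_\rr|$. The theorem therefore covers all weights $0<n_\rb\le\min(n_\rl,n_\rr)$. This is the range in which $n_\rb$ can be read as the number of colours allowed on both boundaries \cite{JS2}. In particular it covers the one-boundary model $n_\rl=1$, $n_\rb=n_\rr$ for every $n_\rr>0$.

For $n_\rl=n_\rr=n_\rb=1$, Eq.~(\ref{Psi}) is Cardy's formula \cite{Cardy}, proved by Smirnov \cite{Smirnov}. Recent preprints establish conformal invariance for square-lattice random-cluster models with the usual boundary conditions \cite{OAI,ADHLM}. Continuum counterparts of the weighted boundaries are studied in \cite{MSW,JSW}. We know of no earlier proof of conformal invariance for percolation with boundary loop weights different from one.

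Our observable extends the one of Khristoforov and Smirnov \cite{KS}, and the grouping of states in Lemma~\ref{vertex} is theirs. That discrete holomorphicity selects integrable boundary weights was found in \cite{Ikhlef,GLR}; see \cite{DJS2} for such weights in dilute models. The use of positivity in a contour identity is borrowed from \cite{DCS}. The new ingredients are a pair of observables adapted to two boundaries, an exact boundary identity for them, and an a priori estimate that needs no correlation inequality for the weighted measure.

The following notation is used throughout:
\begin{equation}\label{notation}
\begin{tabular}{ll}
$\sigma=+1,\,-1$ & The colours black and white\\
$\theta_k=\pi(1-r_k)/3$ & An angle in $(-\pi/3,\pi/3)$\\
$\Theta=(\theta_\rr+\theta_\rl)/2,\ \ \Delta=(\theta_\rr-\theta_\rl)/2$ & Half-sum and half-difference\\
$\omega=\pi r_\rb/6$ & An angle in $(0,\pi/2-|\Theta|)$\\
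$[u]=\sin(\pi/3+u)/\sin(\pi/3)$ & So that $n_k=[\theta_k]/[-\theta_k]$\\
$c,C,K,\Lambda$ & Positive constants independent of $\delta$
\end{tabular}
\end{equation}

In sections 2--4 we set up the combinatorics in three steps, with zero, one and two distinguished boundaries. All identities there are exact on a finite lattice. In section 5 we take the scaling limit, and in section 6 we identify it and interpret the parameters $r_\rl,r_\rr,r_\rb$. Section 7 lists what remains open.

\section{Zero-boundary case}

We first describe the states without weighting them, and recall what we need from ordinary percolation.

\subsection{States with a defect}

Identify each bond of $\Omega_\delta$ with its midpoint. Join the centre of each triangle to its three bonds by \emph{half-edges}, and give each boundary bond an additional \emph{outer} half-edge. Every bond then has two half-edges. For any bond $z$, let $\cW(z)$ be the collection of sets $\xi$ of half-edges such that:
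\begin{enumerate}
\item each triangle contains $0$ or $2$ half-edges of $\xi$;
\item the bond $z$ has exactly one, and every other bond has $0$ or $2$;
\item $\xi$ has no outer half-edge on $J$, an odd number on $I_\rl$, and an even number on $I_\rr$.
\end{enumerate}
The outer half-edges of $\xi$ are its \emph{ends}. We order them along $I$, from $a$ to $b$. A state consists of closed loops, of \emph{half-loops} joining two ends, and of one \emph{defect line} joining $z$ to an end. A half-loop cuts $\Omega_\delta$ in two. Its \emph{inside} is the part that does not contain $J$, and it \emph{encloses} the points of that part.

Colour the sites of $I$ by starting with $a$ black and changing colour at each end. By condition 3, $d$ and $b$ are white. The \emph{type} $\sigma$ of an end is the colour of the site that follows it. For $z\in J$, the states are exactly the interface configurations of the colourings of section 1.

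Two operations will be used. Adding modulo $2$ a path $\gamma$ of inner half-edges from $z$ to $z'$ is a bijection from $\cW(z)$ to $\cW(z')$ that preserves the ends. Adding the hexagon around an interior site \emph{flips} that site and preserves $\cW(z)$.

The vertices of the triangles traversed by a half-loop form two paths of sites, one on each side, which we call its \emph{banks}. No bond of a bank, except possibly $z$, is crossed by $\xi$. The inside bank contains no site of $J$. A site belongs to the banks of at most six half-loops.

\subsection{Two percolation estimates}

\begin{lemma}\label{perc}
Consider critical site percolation on the triangular lattice of mesh $\delta$.

(i) There is $\alpha>0$ such that an annulus with radii $\delta\le R_1\le R_2$ is crossed by a monochromatic path with probability at most $C(R_1/R_2)^\alpha$.

(ii) Let $X$ be the largest number of disjoint monochromatic crossings of an annulus with radii $R\geq\delta$ and $2R$. Then $\E\,e^{\lambda X}\le K(\lambda)<\infty$ for every $\lambda>0$, uniformly in $R$ and $\delta$.
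\end{lemma}

\begin{proof}
Part (i) is the standard consequence of the Russo--Seymour--Welsh estimates \cite{Werner}. For (ii), it suffices to show that $m$ disjoint black crossings exist with probability at most $e^{-cm^2}$ for large $m$. We may assume $m\le CR/\delta$, since otherwise the event is empty.

Cut the annulus into $\lfloor\epsilon m\rfloor$ rings of equal width $w$. For small $\epsilon$, $w$ is a large multiple of $\delta$. Cover the middle circle of a ring by at most $C\epsilon m$ discs of radius $w/20$ centred on it. A black crossing of the ring contains an arm from one of these discs to distance $w/4$, and a given disc has such an arm with probability at most some $p<1$. By the BK inequality, the ring has $m$ disjoint black crossings with probability at most $\binom{m+\lceil C\epsilon m\rceil}{m}p^m$. This is less than $p^{m/2}$ if $\epsilon$ is small. Independence of the rings gives the claim.
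\end{proof}

\section{One-boundary case}

We next describe what a single distinguished arc contributes. The two identities of this section hold for each arc, whatever parameters are chosen on the other.

\subsection{Weights and phases}

Besides $\theta_k$, attach to $I_k$ an arbitrary real number $\varphi_k$. Give an end of type $\sigma$ on $I_k$ the \emph{phase}
\[
\eta=\varphi_k+\sigma\theta_k/2,
\]
and put
\[
p_k^\sigma=\cos\Big(\frac\pi3+\frac{\sigma\theta_k}2\Big),\qquad t_k^2=\frac3{4p_k^+p_k^-},\qquad t_k>0 .
\]
The real weight $W(\xi)$ of $\xi\in\cW(z)$ is the product of the following factors. Here $\eta$ and $\eta'$ are the phases of the first and second end of a half-loop.
\begin{equation}\label{weights}
\begin{tabular}{l|l}
Object & Factor\\ \hline
Unmarked site of $I_k$ with colour $\sigma$ & $p_k^\sigma$\\
End on $I_k$ & $t_k$\\
Half-loop not enclosing $z$ & $[\eta-\eta']$\\
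Half-loop enclosing $z$ & $[\eta'-\eta]$
\end{tabular}
\end{equation}
Let $\eta(\xi)$ be the phase of the end of the defect line. The observable is
\begin{equation}
F(z)=\sum_{\xi\in\cW(z)}W(\xi)\,e^{i\eta(\xi)}.
\end{equation}

\subsection{The bulk identity}

\begin{lemma}\label{vertex}
If $z_1,z_2,z_3$ are the bonds of a triangle with centre $v$, then
\[
\sum_{j=1}^3(z_j-v)F(z_j)=0 .
\]
\end{lemma}

\begin{proof}
Number the bonds counterclockwise, so that $z_j-v$ is proportional to $\tau^{j-1}$ with $\tau=e^{2\pi i/3}$. Group the states of $\cW(z_1)\cup\cW(z_2)\cup\cW(z_3)$ into triples that agree outside the triangle. The states of a triple have the same ends and the same boundary colours. A half-loop that avoids the triangle has the same factor in all three.

Either one or three strands leave the triangle. If there is one, or if there are three of which two are joined outside, the three states have the same $We^{i\eta}$. Their contributions cancel because $1+\tau+\tau^2=0$.

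Otherwise the three strands reach three ends. By planarity we may assume that the strands from $z_1,z_2,z_3$ reach $I$ in this order, with phases $\eta_1,\eta_2,\eta_3$. In the state with defect $z_j$, the other two strands form a half-loop, which encloses $z_j$ only for $j=2$. The triple thus contributes a multiple of
\[
e^{i\eta_1}[\eta_2-\eta_3]+\tau e^{i\eta_2}[\eta_3-\eta_1]+\tau^2e^{i\eta_3}[\eta_1-\eta_2].
\]
Expand the sines. The coefficient of $e^{i(\eta_1+\eta_2-\eta_3)}$ is proportional to $e^{i\pi/3}-\tau e^{-i\pi/3}=0$, and the other two coefficients vanish by cyclic symmetry.
\end{proof}

\subsection{The boundary identity}

Let $s$ be an unmarked site of $I_k$. We define a real number $T(s)$ as a sum over sets of half-edges that have no defect, satisfy condition 1, and have no end on $J$. The site $s$ is split in two halves. The boundary colour changes at each end and also in the middle of $s$, and we keep only the sets for which $d$ and $b$ are white. The weight is given by (\ref{weights}), with two changes: ``enclosing $z$'' becomes ``enclosing $s$'', and the split site has the factor $t_kp_k^+p_k^-$.

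\begin{lemma}\label{bdry}
Let $z$ be the bond between two unmarked sites $s$ and $s'$ of $I_k$, with $s$ first. Then
\[
T(s')-T(s)=\sqrt3\;\Im\big(e^{-i\varphi_k}F(z)\big),\qquad |T(s)|\le C\sum_{\xi\in\cW(z)}|W(\xi)| .
\]
\end{lemma}

\begin{proof}
Only differences of phases enter $W$, so we may take $\varphi_k=0$. We drop the index $k$. Adding or removing the outer half-edge at $z$ maps $\cW(z)$ bijectively onto the terms of $T(s)$, and also onto those of $T(s')$. This changes no factor except those of $s$, of $s'$, and of the line through $z$.

Suppose first that $\xi$ uses the outer half-edge at $z$, and that this end has type $\sigma$. The colours of $(s,s')$ are $(-\sigma,\sigma)$, and $\eta(\xi)=\sigma\theta/2$. The corresponding terms of $T(s)$ and $T(s')$ are $p^\sigma W(\xi)$ and $p^{-\sigma}W(\xi)$. Their difference is
\[
(p^{-\sigma}-p^\sigma)W(\xi)=\sqrt3\,\sin(\sigma\theta/2)\,W(\xi).
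\]

Suppose next that $\xi$ uses the inner half-edge. Then $s$ and $s'$ have the same colour $\sigma$. Put $\psi=\eta(\xi)$. The defect line becomes a half-loop with an end at $z$.

In $T(s)$ the new end has type $\sigma$, and the half-loop encloses $s$ exactly when its other end precedes $z$. In both cases its factor is $[\sigma\theta/2-\psi]$. In $T(s')$ the new end has type $-\sigma$, and the half-loop encloses $s'$ exactly when its other end follows $z$. In both cases its factor is $[\sigma\theta/2+\psi]$.

The new end and the split site multiply either term by $t^2p^+p^-/p^\sigma=3/(4p^\sigma)$. The difference of the two terms is therefore
\[
\frac3{4p^\sigma}\big([\sigma\theta/2+\psi]-[\sigma\theta/2-\psi]\big)W(\xi)=\sqrt3\,\sin\psi\;W(\xi).
\]
Summing over $\xi$ gives the identity. Each term of $T(s)$ is a bounded multiple of $W(\xi)$, which gives the inequality.
\end{proof}

\section{Two-boundary case}

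\subsection{Two observables for one model}

We now take $\varphi_\rl=0$ and $\varphi_\rr=\varphi_\pm$, where
\[
\varphi_\pm=-\pi/6\pm\omega .
\]
This defines two weights $W_\pm$ and two observables $F_\pm$.

The number of ends between the two ends of a half-loop is odd if it encloses $z$ and even otherwise. Its ends therefore have equal types in the first case and opposite types in the second. If the first end has type $\sigma$, the factors (\ref{weights}) become
\begin{equation}\label{table2}
\begin{tabular}{l|ll}
Position of the ends & Not enclosing $z$ & Enclosing $z$\\ \hline
Both on $I_k$ & $[\sigma\theta_k]$ & $1$\\
One on each arc & $[\sigma\Theta-\varphi_\pm]$ & $[\varphi_\pm+\sigma\Delta]$
\end{tabular}
\end{equation}
We call the half-loops of the second row \emph{mixed}. We have $[\sigma\Theta-\varphi_\pm]=\cos(\omega\mp\sigma\Theta)/\sin(\pi/3)$, which is positive by (\ref{range}). Comparison with (\ref{param}) gives, for both signs,
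\begin{equation}\label{nb}
[\Theta-\varphi_\pm]\,[-\Theta-\varphi_\pm]=n_\rb\,[-\theta_\rl]\,[-\theta_\rr].
\end{equation}

\begin{lemma}\label{onJ}
For $z\in J$, up to a positive factor that depends neither on $z$ nor on the sign,
\begin{equation}\label{Jvalue}
F_\pm(z)=e^{-i\theta_\rl/2}Z_\rl(z)+q_\pm Z_\rr(z),\qquad
q_\pm=\frac{[-\Theta-\varphi_\pm]}{[-\theta_\rr]}\,e^{i(\varphi_\pm-\theta_\rr/2)} .
\end{equation}
Moreover $q_+\ne q_-$.
\end{lemma}

\begin{proof}
No half-loop encloses $z$. The defect line ends just after the last site of $I$ in the cluster of the black part of $J$. Its end has type $-$, and lies on $I_\rr$ exactly for the colourings counted by $Z_\rr$. The half-loops whose first end has type $+$ are the outer contours of the other black clusters that meet $I$.

One checks from (\ref{fug}) that $\mu_k=p_k^+/p_k^-$ and $\nu_k=t_k^2[-\theta_k]$. Up to a constant, the local factors in (\ref{model}) thus amount to $p_k^\sigma$ for each site and $t_k[-\theta_k]^{1/2}$ for each end. With this convention a half-loop with both ends on $I_k$ has the same total factor in (\ref{model}) as in $W_\pm$. By (\ref{nb}), so does a pair of mixed half-loops whose first ends have opposite types.

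The mixed half-loops are nested around $d$ and alternate in type. Recall that $d$ is white. If the defect line ends on $I_\rl$, they can all be paired, and the ratio of $W_\pm$ to the weight (\ref{model}) comes from the end of the defect line. It equals $[-\theta_\rl]^{-1/2}$. If the defect line ends on $I_\rr$, one mixed half-loop with first end of type $-$ is left over. The ratio is then $[-\theta_\rl]^{-1/2}[-\Theta-\varphi_\pm]/[-\theta_\rr]$. This proves (\ref{Jvalue}).

Finally, $q_+-q_-$ is a non-zero multiple of
\[
\cos(\omega+\Theta)e^{i\omega}-\cos(\omega-\Theta)e^{-i\omega}=ie^{i\Theta}\sin2\omega\ne0 . \qedhere
\]
\end{proof}

\subsection{Positivity}

Put $S(z)=\sum_{\xi\in\cW(z)}W_+(\xi)$.

\begin{lemma}\label{cone}
All half-loop factors of $W_+$ lie in an interval $[\Lambda^{-1},\Lambda]$, and $|W_-|\le CW_+$. For every bond $z$,
\begin{equation}\label{coneineq}
|F_\pm(z)|\le CS(z),\qquad \Re F_+(z)\ge cS(z),\qquad \Re\big(e^{-i\varphi_+}F_+(z)\big)\ge cS(z).
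\end{equation}
\end{lemma}

\begin{proof}
Let $m_\pm=[\varphi_\pm+\Delta][\varphi_\pm-\Delta]=\frac23\big(\cos2\Delta-\cos(\frac\pi3\pm2\omega)\big)$. Then
\[
m_+-m_-=\tfrac2{\sqrt3}\sin2\omega>0,
\]
\[
m_++m_-=\tfrac23(2\cos2\Delta-\cos2\omega)=(1+n_\rl n_\rr-n_\rb)[-\theta_\rl][-\theta_\rr]\ge0 .
\]
Hence $m_+>0$ and $|m_-|\le m_+$. The numbers $[\varphi_++\Delta]$ and $[\varphi_+-\Delta]$ have positive product and positive sum $2[\varphi_+]\cos\Delta$, so both are positive. This proves the first claim.

The mixed half-loops that enclose $z$ are the outer ones. Within this family, and within the remaining one, consecutive half-loops have first ends of opposite types. Pair them off in each family. A pair in the first family contributes $m_\pm$, and a pair in the second contributes (\ref{nb}). At most two half-loops are left over, so $|W_-|\le CW_+$.

The phases that occur in $F_+$ are $\pm\theta_\rl/2$ and $\varphi_+\pm\theta_\rr/2$. Since $|\theta_k|<\pi/3$ and $|\varphi_+|<\pi/3$, each differs by less than $\pi/2$ both from $0$ and from $\varphi_+$. This gives (\ref{coneineq}).
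\end{proof}

\section{The scaling limit}

\subsection{Counting the lines that come from the boundary}

Fix a centre and a length $R\ge10\delta$, and let $B(\ell)$ be the disc of radius $\ell R$. In this subsection and the next we assume that $B(4)$ does not meet $I$, and that $z\in B(1)$. The discs may meet $J$. Let $\E_z$ be the expectation on $\cW(z)$ for the probability $W_+/S(z)$.

For $2\le\ell<4$, let $N(\ell)$ be the number of ends whose line reaches a triangle with a vertex in $B(\ell)$. An \emph{$\ell$-class} is an orbit of $\cW(z)$ under the flips of the interior sites in $B(\ell)$. Following each line from its end until it first enters such a triangle, we see that $N(\ell)$ is constant on a class. So are the boundary colours and the half-loops that do not reach these triangles. Therefore:
\begin{equation}\label{density}
\text{on an $\ell$-class, any two weights $W_+$ have ratio at most $\Lambda^{N(\ell)}$.}
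\end{equation}
The next lemma turns this crude bound into a uniform one.

\begin{lemma}\label{moments}
For every $\lambda>0$ we have $\E_z\,e^{\lambda N(2)}\le K(\lambda)$, where $K(\lambda)$ depends only on $\lambda$ and $\Lambda$.
\end{lemma}

\begin{proof}
Put $\ell_j=4-2^{1-j}$, $N_j=N(\ell_j)$ and $R_j=2^{-j}R/10$. Let $j_*$ be the first index with $R_j<\delta$. We claim that for $j<j_*$, under the \emph{uniform} law on any $\ell_{j+1}$-class,
\begin{equation}\label{unif}
\E_{\rm unif}\,e^{\lambda N_j}\le\exp\big(K_1(\lambda)2^j\big)\qquad\text{for all }\lambda>0 .
\end{equation}

Cover the circle halfway between $\partial B(\ell_j)$ and $\partial B(\ell_{j+1})$ by at most $C2^j$ evenly spaced discs of radius $R_j$ centred on it. The concentric discs $D_i$ of radius $4R_j$ lie in $B(\ell_{j+1})\setminus B(\ell_j)$, so they do not contain $z$. Every cycle of interior sites in $D_i$ is thus crossed an even number of times by $\xi$. Hence the crossed bonds between these sites are the bichromatic bonds of a colouring. Under the uniform law we may take the colours to be independent and fair.

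Let $X_i$ be the largest number of disjoint monochromatic crossings, made of these sites, of the annulus of radii $2R_j$ and $4R_j$ in $D_i$. A half-loop that passes through the $i$th small disc provides such a crossing by its inside bank, because this bank avoids $J$. By Menger's theorem some set of $X_i$ sites meets all these crossings, so there are at most $6X_i$ such half-loops. It follows that $N_j\le1+12\sum_iX_i$.

The discs $D_i$ split into a bounded number of families of disjoint discs, and within a family the $X_i$ are independent. H\"older's inequality and Lemma~\ref{perc}(ii) now give (\ref{unif}).

Choose $p\ge1$ with $\Lambda^{1/p}\le e^{\lambda/4}$, and condition on the $\ell_{j+1}$-class. By Jensen's inequality, (\ref{density}) and (\ref{unif}),
\[
\E_z\big[e^{\lambda N_j}\,\big|\,\text{class}\big]\le
\E_z\big[e^{p\lambda N_j}\,\big|\,\text{class}\big]^{1/p}\le
e^{\lambda N_{j+1}/4}\exp\big(K_1(p\lambda)2^j\big).
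\]
Take expectations and use Jensen's inequality again. The numbers $E_j=\log\E_ze^{\lambda N_j}$ then satisfy
\[
E_j\le K_1(p\lambda)2^j+\tfrac14E_{j+1}.
\]
At the last scale, counting the bonds near a circle gives $N_{j_*}\le CR/\delta\le C'2^{j_*}$. Iterating the inequality, we obtain $E_0\le2K_1(p\lambda)+C'\lambda$.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{holder}
Let $z$ and $z'$ be joined by a path $\gamma$ of inner half-edges in $B(\epsilon)$, with $\epsilon\le1$. Then $S(z')\le CS(z)$. If in addition $z\in J$ or $B(2)\subset\Omega_\delta$, then
\[
|F_\pm(z)-F_\pm(z')|\le C(\epsilon+\delta/R)^\alpha S(z).
\]
\end{lemma}

\begin{proof}
Let $\xi\in\cW(z)$, $\xi'=\xi+\gamma$ and $N=N(2)$. A half-loop of $\xi$ that shares no triangle with $\gamma$ is also a half-loop of $\xi'$, with the same factor. Hence $W_+(\xi')\le\Lambda^NW_+(\xi)$, and the first claim follows from Lemma~\ref{moments}.

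Let $\cal A$ be the event that some half-loop of $\xi$ shares a triangle with $\gamma$. Outside $\cal A$, the states $\xi$ and $\xi'$ have the same half-loops and their defect lines have the same end. They contribute equally to $F_\pm(z)$ and $F_\pm(z')$. By Lemma~\ref{cone} and (\ref{density}),
\[
|F_\pm(z)-F_\pm(z')|\le CS(z)\,\E_z\big[\Lambda^N1_{\cal A}\big]
\le CS(z)\,\E_z\big[\Lambda^{2N}\big]\max_{2\text{-classes}}{\bf P}_{\rm unif}({\cal A}).
\]
It remains to bound the last probability.

If $z\in J$, the state is the interface configuration of a colouring. On $\cal A$, the inside bank of the half-loop contains a monochromatic path of interior sites from $B(\epsilon+2\delta/R)$ to the boundary of $B(2)$. Lemma~\ref{perc}(i) applies.

If $B(2)\subset\Omega_\delta$, condition also on the defect line $L$. The state is then uniform over the flips of those sites of $B(2)$ that belong to no triangle traversed by $L$. Removing $L$ leaves the interfaces of a colouring, which we may take to be independent and fair on these sites. On $\cal A$, take the bank of the half-loop on the side that does not contain $L$. It is monochromatic, and none of its sites belongs to a triangle traversed by $L$. Lemma~\ref{perc}(i) applies again.
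\end{proof}

From now on we divide $S$, $F_\pm$ and $T$ by $S(z_0)$, where $z_0$ is a bond closest to a fixed point of $\Omega$. Any two bonds near a given point of $\Omega\cup J$ are joined by a path of small diameter. Near $J$ one goes straight to the boundary and then follows it, using the uniform convergence of the boundary curves. Lemma~\ref{holder} therefore shows that, on compact subsets of $\Omega\cup J$, the function $S$ is bounded above and below and the $F_\pm$ are asymptotically equicontinuous.

Every sequence $\delta\to0$ thus has a subsequence along which $F_\pm$ converge, uniformly on these compact sets, to continuous functions $f_\pm$. Summing Lemma~\ref{vertex} shows that the discrete integral of $F_\pm$ around any lattice triangle contained in $\Omega_\delta$ vanishes. By Morera's theorem, $f_\pm$ are holomorphic in $\Omega$. By (\ref{coneineq}),
\begin{equation}\label{limcone}
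\Re f_+>0,\qquad \Re(e^{-i\varphi_+}f_+)>0,\qquad |f_-|\le C|f_+|\qquad\text{on }\Omega\cup J .
\end{equation}

\subsection{The boundary condition}

Lemma~\ref{holder} gives no control close to $I$. There we use positivity instead.

\begin{lemma}\label{reflect}
The functions $f_\pm$ extend holomorphically across the interior of each side of $I_\rl$ and $I_\rr$. On $I_\rl$ they are real, and on $I_\rr$ the functions $e^{-i\varphi_\pm}f_\pm$ are real.
\end{lemma}

\begin{proof}
Rotate the picture so that the side is horizontal, with the domain above it. Take the point under study as the origin, and work in a small half-disc around it. Let $G$ be $e^{-i\varphi_k}F_+$ or $e^{-i\varphi_k}F_-$, with the value of $\varphi_k$ appropriate to the arc and to the sign.

Number the rows of horizontal bonds $j=0,1,\dots$, starting on the boundary. For a real Lipschitz function $g$ with compact support, put
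\[
\Sigma_j(g)=\delta\sum_{z\in\text{row }j}g(\Re z)\,G(z).
\]
Multiply the identity of Lemma~\ref{vertex} by $g(\Re v)$ and sum over the triangles between rows $j$ and $j+1$. Each slanted bond occurs twice, with opposite signs and with arguments of $g$ that differ by $\delta/2$. The values of $S$ on the three bonds of a triangle are comparable, since the states of a triple in Lemma~\ref{vertex} differ in at most one half-loop factor. Hence
\begin{equation}\label{row}
|\Sigma_{j+1}(g)-\Sigma_j(g)|\le C\,{\rm Lip}(g)\,\delta^2\,{\sum}'S(z),
\end{equation}
where $\sum'$ runs over the bonds of row $j+1$ whose abscissa is within $\delta$ of the support of $g$.

First take the sign $+$ and the functions $g_j(u)=\max(h+Kj\delta-|u|,0)$, with $h>0$ small. We have $g_{j+1}\ge g_j$ everywhere, and $g_{j+1}-g_j\ge(K-1)\delta$ on the range of $\sum'$ for $g_j$. By (\ref{coneineq}) and (\ref{row}),
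\[
\Re\Sigma_{j+1}(g_{j+1})-\Re\Sigma_j(g_j)\ge\big(c(K-1)-C\big)\,\delta^2\,{\sum}'S(z)\ge0
\]
once $K$ is large enough. For $j\delta$ close to $h/K$, the sum $\Sigma_j(g_j)$ involves only a compact subset of $\Omega$, so it is bounded. By monotonicity and (\ref{coneineq}),
\begin{equation}\label{L1}
\delta\sum_{z\in\text{row }j,\ |\Re z|\le h/2}S(z)\le C\qquad\text{for }0\le j\delta\le h/K .
\end{equation}

Now take either sign, and let $g$ be smooth and supported in $(-h/4,h/4)$. Lemma~\ref{bdry}, summation by parts and (\ref{L1}) give $\Im\Sigma_0(g)=O(\delta)$. By (\ref{row}) and (\ref{L1}), $\Sigma_j(g)-\Sigma_0(g)=O(j\delta)$. In the limit, for small $y>0$,
\[
\int_{-h/4}^{h/4}|f_\pm(u+iy)|\,du\le C,\qquad
\Big|\int g(u)\,\Im\big(e^{-i\varphi_k}f_\pm(u+iy)\big)\,du\Big|\le C_g\,y .
\]
Thus $e^{-i\varphi_k}f_\pm$ has a real boundary value in the sense of distributions. The reflection principle for such boundary values \cite[Sect.~3.1]{Hormander} concludes the proof.
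\end{proof}

\section{The conformal significance of the numbers $r$}

Transport $f_\pm$ to the upper half-plane, so that $I_\rr,J,I_\rl$ become $(-\infty,0)$, $(0,1)$, $(1,\infty)$. After reflection, the image of a corner of $I_k$ is an isolated singularity. Around it $e^{-i\varphi_k}f_+$ has positive real part and $|f_-|\le C|f_+|$, so the singularity is removable. Lemma~\ref{reflect} therefore holds on the whole of both intervals.

Since $q_+\ne q_-$, we can define holomorphic functions $Y_\rl,Y_\rr$ by
\begin{equation}\label{defY}
f_\pm=e^{-i\theta_\rl/2}Y_\rl+q_\pm Y_\rr .
\end{equation}
By Lemma~\ref{onJ}, their values on $(0,1)$ are the limits of $Z_\rl$ and $Z_\rr$, with a common normalisation. These values are non-negative, and by (\ref{limcone}) they never vanish together.

\subsection{Local exponents}

We use the identity
\[
\sin(u_2-u_1)\,e^{iu}=\sin(u_2-u)\,e^{iu_1}+\sin(u-u_1)\,e^{iu_2}.
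\]
Apply it first with $(u,u_1,u_2)=-(\varphi_\pm+\theta_\rl/2,\ \theta_\rr/2,\ \pi/3-\theta_\rr/2)$. Apply it next with $(u,u_1,u_2)=(\varphi_\pm-\theta_\rr/2,\ -\theta_\rl/2,\ \pi/3+\theta_\rl/2)$, and use (\ref{nb}). Then (\ref{defY}) takes the two forms
\begin{align}
e^{-i\varphi_\pm}f_\pm&=|q_\pm|\,e^{-i\theta_\rr/2}(Y_\rl+Y_\rr)+\lambda_\pm\,e^{-i(\pi/3-\theta_\rr/2)}Y_\rl,\label{at0}\\
f_\pm&=e^{-i\theta_\rl/2}\Big(Y_\rl+\frac{n_\rb}{n_\rl}Y_\rr\Big)+\lambda'_\pm\,e^{i(\pi/3+\theta_\rl/2)}Y_\rr,\label{at1}
\end{align}
with real constants $\lambda_\pm,\lambda'_\pm$. Both real $2\times2$ systems are invertible, because (\ref{defY}) is. The left-hand sides are real on $(-\infty,0)$ and on $(1,\infty)$ respectively.

It follows that, in each row of the table below, the two functions are real on both intervals adjacent to the point. By reflection they are single-valued and holomorphic in a punctured neighbourhood of it.
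\begin{equation}\label{local}
\begin{tabular}{c|ll}
Point & \multicolumn{2}{l}{Functions}\\ \hline
$0$ & $x^{-(1-r_\rr)/6}(Y_\rl+Y_\rr)$ & $x^{-(1+r_\rr)/6}\,Y_\rl$\\
$1$ & $(1-x)^{-(r_\rl-1)/6}\big(Y_\rl+\frac{n_\rb}{n_\rl}Y_\rr\big)$ & $(1-x)^{-(3-r_\rl)/6}\,Y_\rr$\\
$\infty$ & $x^{(1-r_\rb)/6}f_+$ & $x^{(1+r_\rb)/6}f_-$
\end{tabular}
\end{equation}

\begin{lemma}\label{regular}
The six functions in (\ref{local}) are holomorphic at the corresponding points.
\end{lemma}

\begin{proof}
Since $\Re f_+>0$, we have $|f_\pm(x)|\le C(1+|x|^2)/\Im x$. This polynomial bound excludes essential singularities.

At $0$ the two exponents differ by $r_\rr/3$, which is not an integer. The vector $(f_+,f_-)$ therefore has a unique leading term $x^\beta(v_+,v_-)$. As $|f_-|\le C|f_+|$, we have $v_+\ne0$. Now $e^{-i\varphi_+}f_+$ is real on $(-\infty,0)$ and has positive real part. Its argument thus stays within $\pi/2$ of its value on $(-\infty,0)$, which forces $|\beta|\le1/2$. Both exponents $(1\mp r_\rr)/6$ are less than $1/2$, so a pole would give $\beta<-1/2$. Hence there is no pole.

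The same argument applies at $1$. There the exponents $(r_\rl-1)/6$ and $(3-r_\rl)/6$ are less than $1/2$ and differ by a non-integer, and $f_+$ is real on $(1,\infty)$.

At infinity, $f_+$ behaves like $x^\beta$ with $\beta\in(r_\rb-1)/6+{\bf Z}$, and again $|\beta|\le1/2$. Since $0<r_\rb<3$, this gives $\beta=(r_\rb-1)/6$. The exponent of $f_-$ lies in $-(1+r_\rb)/6+{\bf Z}$ and is at most $\beta$. Since $r_\rb/3<1$, it is at most $-(1+r_\rb)/6$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We follow Riemann's classical argument. Let $w=Y_\rl Y_\rr'-Y_\rl'Y_\rr$. In each row of (\ref{local}) the two exponents add up to $1/3$. By Lemma~\ref{regular} and reflection, $x^{2/3}(1-x)^{2/3}w$ is entire and bounded, hence constant.

This constant is not zero. Otherwise $f_-/f_+$ would be constant. It is real on $I_\rl$, and its argument on $I_\rr$ is $-2\omega$ modulo $\pi$, so $f_-$ would vanish identically. On $(0,1)$ this is impossible by (\ref{defY}). Indeed the arguments of the two coefficients there differ by $|\varphi_--\Delta|<2\pi/3+\pi/3$, while $Y_\rl,Y_\rr$ are non-negative and not both zero.

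In particular, none of the six functions in (\ref{local}) vanishes at its point. The functions $Y_\rl,Y_\rr$ span the solutions of a second-order linear equation. The coefficient of its first derivative is $-w'/w$. The other coefficient, $(Y_\rl'Y_\rr''-Y_\rl''Y_\rr')/w$, is rational. It has at most double poles at $0$ and $1$, it has no other pole, and it is $O(x^{-2})$ at infinity. It is therefore fixed by the exponents, and the equation reads
\begin{equation}\label{BPZ}
\frac32\,y''+\Big(\frac1x+\frac1{x-1}\Big)y'-\Big(\frac{h_b}{x^2}+\frac{h_a}{(x-1)^2}+\frac{h_d-h_a-h_b}{x(x-1)}\Big)y=0,
\end{equation}
with
\begin{equation}\label{hs}
h_b=\frac{r_\rr^2-1}{24},\qquad h_a=\frac{(2-r_\rl)^2-1}{24},\qquad h_d=\frac{r_\rb^2-1}{24}.
\end{equation}

Removing the factor $x^{(1+r_\rr)/6}(1-x)^{(r_\rl-1)/6}$ turns (\ref{BPZ}) into the hypergeometric equation with parameters $(A,B;1+\rho)$. By the first row of (\ref{local}), $Y_\rl+Y_\rr$ and $Y_\rl$ are its two Frobenius solutions at $0$. Hence $Y_\rl+Y_\rr$ is a multiple of (\ref{Y}), and $Y_\rl/(Y_\rl+Y_\rr)$ is a multiple of (\ref{Psi}).

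By the second row, $Y_\rr/(Y_\rl+Y_\rr)\to0$ as $x\to1$. Gauss's formula for $\hyp$ at $1$ shows that $\Psi(1)=1$, so the second multiple is one. The limits in the theorem are thus the same along every subsequence, and the theorem follows.\hfill$\square$

\subsection{Conformal weights and Carleson's triangle}

Equation (\ref{BPZ}) is the level-two null-vector equation at central charge zero, for a field of weight $h_{1,2}=0$ in the presence of three boundary fields. With the Kac formula $h_{r,s}=((3r-2s)^2-1)/24$, the weights (\ref{hs}) are
\[
h_b=h_{r_\rr,r_\rr},\qquad h_a=h_{r_\rl,r_\rl+1},\qquad h_d=h_{r_\rb,r_\rb}.
\]
The first two are the values predicted in \cite{JS1} for the beginning of a weighted boundary, without and with one line attached. The third is the value predicted in \cite{DJS} for the junction of two weighted boundaries.

Being a ratio of two solutions, $\Psi$ is a Schwarz triangle function. Theorem~\ref{main} therefore has a geometric form. Map $\Omega$ conformally onto the circular triangle on the sphere whose angles at the images of $b,a,d$ are
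\[
\pi r_\rr/3,\qquad \pi(2-r_\rl)/3,\qquad \pi r_\rb/3,
\]
placed so that $b$ goes to $0$, the arc $J$ goes to $(0,1)$, and $I_\rr$ goes into a straight line. Then the limiting probability that there is no crossing is the image of $z$.

Since $\Psi$ determines these angles, different loop weights give different scaling limits. The three parameters also enter on the same footing, as the three angles. This is a geometric counterpart of the symmetry between them that was noticed in the Gram determinant of \cite{JS2}. For instance, when $n_\rl=1$ and $n_\rr=n_\rb=1/2$ the angles are $\pi/2,\pi/3,\pi/2$, and
\[
\Psi(x)=\frac{(1+\sqrt x)^{1/3}-(1-\sqrt x)^{1/3}}{(1+\sqrt x)^{1/3}+(1-\sqrt x)^{1/3}} .
\]

\section{Conclusion}

We have obtained from the lattice a three-parameter family of conformally invariant crossing formulae, together with the differential equation and the conformal weights predicted for the two-boundary loop model.

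The full prediction of \cite{JS1,DJS} goes further, and we have not proved it. Our bulk weight is $n=1$. The fugacities (\ref{fug}) and the polygonal shape of $I$ are needed for the boundary condition of Lemma~\ref{reflect}, although the limit should depend on neither. The restriction (\ref{range}) provides the positivity of Lemma~\ref{cone}, and it excludes large values of $n_\rb$, where $r_\rb$ becomes imaginary. Finally, we have treated neither the convergence of interfaces nor the partition function on the annulus.

\end{document}
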